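\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\tM}{\tilde M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Flatness and entropy without conjugate points]{Flatness, amenability and positive entropy for quasi-convex manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geodesic flow, conjugate points, quasi-convexity, amenable group, topological entropy}

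\begin{abstract}
Let $(M,g)$ be a smooth closed manifold without conjugate points whose universal covering is quasi-convex. We prove that $g$ is flat if and only if $\pi_1(M)$ is amenable. In particular, either $g$ is flat or its geodesic flow has positive topological entropy. No hyperbolicity, divergence of geodesic rays or continuity of horospheres is assumed.
\end{abstract}

\maketitle

\section{Introduction}

It is an old open problem whether flat manifolds are the only closed manifolds without conjugate points whose geodesic flow has zero topological entropy. By a theorem of Freire and Ma\~n\'e \cite{FM}, the topological entropy of such a flow is the exponential growth rate of the volume of balls in the universal covering. So the problem asks whether the fundamental group grows exponentially whenever the metric is not flat. A stronger form asks whether the group is then nonamenable.

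Two kinds of partial answers are known. Those of the first kind start from algebraic information about the group. A torus without conjugate points is flat, by Hopf \cite{Hopf} and Burago--Ivanov \cite{BI}. Croke and Schroeder \cite{CS} reduced the case of a solvable fundamental group to this one (see \cite{IK,Dibble} for metrics that are not analytic), and Lebedeva \cite{Leb} proved flatness for groups of polynomial growth. These methods say nothing about groups of intermediate growth. Answers of the second kind start from convexity. Avez \cite{Avez} obtained exponential growth for nonflat manifolds without focal points. Zimmer \cite{Zimmer} obtained nonamenability in nonpositive curvature, and Adams and Ballmann \cite{AB} extended this to Hadamard spaces.

Quasi-convexity of the universal covering (Definition \ref{def-qc}) is a coarse substitute for convexity. It holds for manifolds without focal points, for manifolds with bounded asymptote, and when the fundamental group is Gromov hyperbolic; see \cite[Section 2]{PR}. Potrie and Ruggiero \cite[Theorem 1.2]{PR} obtained positive entropy from quasi-convexity together with two further hypotheses: geodesic rays diverge, and some closed geodesic is hyperbolic. Our main result solves the problem, in its stronger form, under quasi-convexity alone.

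\begin{theorem}\label{main}
Let $(M,g)$ be a closed, connected, $C^\infty$ Riemannian manifold without conjugate points whose universal covering is quasi-convex. Then $\pi_1(M)$ is amenable if and only if $g$ is flat.
\end{theorem}

To explain the difficulty we recall the argument of \cite{AB}. An amenable group preserves a probability measure at infinity. The average of the Busemann functions against this measure is convex, and cocompactness forces it to be affine. Then almost every Busemann function is affine, and the space splits off a Euclidean factor. Each of these steps needs exact convexity. An average of quasi-convex functions has no convexity property in general, and no splitting theorem is available in our setting.

We keep the invariant measure and replace the rest of the argument. Each horofunction defines a flow on the universal covering whose orbits are geodesics, and by quasi-convexity these orbits stay close to each other in the future. A counting argument shows that for almost every horofunction they also stay close in the past. Next we consider the rate at which one horofunction decreases along the flow of another. The main point of the article is that the Borsuk--Ulam theorem bounds the rank of the matrix of these rates by $\dim M$. This gives an action of $\pi_1(M)$ by isometries of a Euclidean space, and an arithmetic argument shows that the rotation part of the action is finite. We obtain central elements in a subgroup of finite index, and finally we show that there are enough of them to make that subgroup abelian. The passage from an amenable group to a finite dimensional affine action is in the spirit of Shalom's work \cite{Shalom}.

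The article is organized as follows. Section 2 collects the background. Section 3 contains the counting argument and Section 4 the bound on the rank. The Euclidean action is constructed in Section 5, and its rotation part is studied in Section 6. Sections 3 to 5 apply to any invariant measure, whether or not the group is amenable. Theorem \ref{main} is proved in Section 7, where we also deduce the following statement.

\begin{theorem}\label{main2}
Let $(M,g)$ be as in Theorem \ref{main}. The following are equivalent:
\begin{enumerate}
\item $g$ is not flat;
\item the geodesic flow of $g$ has positive topological entropy;
\item the geodesic flow of every smooth metric on $M$ has positive topological entropy;
\item $\pi_1(M)$ has exponential growth;
\item the bottom of the spectrum of the Laplacian of the universal covering is positive.
\end{enumerate}
\end{theorem}

A metric with a hyperbolic closed geodesic is not flat, so Theorem \ref{main2} contains the entropy assertion of \cite[Theorem 1.2]{PR}. The divergence of rays is removed, and the hyperbolic orbit is replaced by a condition that is also necessary. Our method does not produce a horseshoe and says nothing about the entropy of the Liouville measure. We do not settle the problem for manifolds whose universal covering is not quasi-convex.

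\section{Preliminaries}

Throughout, $(M,g)$ is a closed, connected, $C^\infty$ Riemannian manifold of dimension $n$ without conjugate points. We write $\tM$ for its universal covering, $d$ for the distance in $\tM$, and $\Gamma$ for the group of deck transformations. Geodesics have unit speed. The exponential maps of $\tM$ are diffeomorphisms, so $\tM$ is homeomorphic to $\RR^n$, all its geodesics are minimizing, and two points $x,y$ are joined by a unique segment $[x,y]$. The closed ball of radius $R$ around $x$ is $B_R(x)$.

We fix $o\in\tM$ and rescale the metric so that $\diam M\le 1$. We choose a Borel set $D$ with $o\in D\subset B_1(o)$ that meets each $\Gamma$-orbit exactly once. For $x\in\tM$ let $[x]\in\Gamma$ be the element with $x\in[x]D$. Thus
\[
d(x,[x]o)\le 1,\qquad [\gamma x]=\gamma[x].
\]
Let $N(R)<\infty$ be the largest number of points of $\Gamma o$ in a ball of radius $R$.

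\subsection{Axes and abelian subgroups}

For $\gamma\in\Gamma$ put $d_\gamma(x)=d(x,\gamma x)$ and $|\gamma|=\inf d_\gamma$. An \emph{axis} of $\gamma\neq 1$ is a geodesic $c$ with $\gamma c(t)=c(t+|\gamma|)$ for all $t$. The Busemann function of a geodesic $c$ is $b_c(x)=\lim_{t\to+\infty}(d(x,c(t))-t)$.

\begin{theorem}[Croke--Schroeder \cite{CS}; Ivanov--Kapovitch {\cite[Lemmas 2.1 and 4.1]{IK}}]\label{axes}
Let $\gamma\in\Gamma\setminus\{1\}$.
\begin{enumerate}
\item We have $|\gamma|>0$ and $|\gamma^m|=m|\gamma|$ for $m\geq1$. The element $\gamma$ has an axis, and every critical point of $d_\gamma$ is a global minimum.
\item If $c$ is an axis of $\gamma$ and $\alpha\in\Gamma$ commutes with $\gamma$, then $b_c(x)-b_c(\alpha x)$ does not depend on $x$.
\end{enumerate}
\end{theorem}

In particular $\Gamma$ is torsion free. The next lemma is also known \cite{CS,Dibble}.

\begin{lemma}\label{abelian}
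Every abelian subgroup $A\subset\Gamma$ is free abelian of rank at most $n$, and $|\cdot|$ extends to a norm on $A\otimes\RR$. If $a$ is central in $\Gamma$, then $d_a\equiv|a|$.
\end{lemma}

\begin{proof}
The cohomological dimension of $\Gamma$ is $n$, so $\dim(A\otimes\RR)\le n$. The formula $|a|=\lim d(o,a^mo)/m$ shows that $|\cdot|$ is homogeneous and subadditive on $A$, so it extends to a seminorm on $A\otimes \RR$. On $A\setminus\{1\}$ it is bounded below by the systole $\ell>0$ of $M$. If it were not a norm, its ball of radius $\ell/2$ would have infinite volume, and would contain a nontrivial element of $A$ by Minkowski's theorem. So it is a norm, and $A$ is discrete in $A\otimes\RR$.

If $a\neq 1$ is central, then $d_a$ descends to $M$ and has a maximum. By Theorem \ref{axes} this maximum is also a minimum.
\end{proof}

We shall obtain flatness from the following result.

\begin{theorem}[Burago--Ivanov \cite{BI}, Lebedeva \cite{Leb}]\label{hopf}
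A closed Riemannian manifold without conjugate points whose fundamental group has polynomial growth is flat.
\end{theorem}

\subsection{Horofunctions and their flows}

\begin{definition}
A \emph{horofunction} is a locally uniform limit of functions $d(\cdot,q_j)-d(o,q_j)$ with $d(o,q_j)\to\infty$. The set of horofunctions is denoted by $\cH$.
\end{definition}

Horofunctions are $1$-Lipschitz and vanish at $o$. With the topology of locally uniform convergence, $\cH$ is a compact metrizable space. It contains $b_c-b_c(o)$ for every geodesic $c$. The group $\Gamma$ acts on it by homeomorphisms:
\[
(\gamma h)(x)=h(\gamma^{-1}x)-h(\gamma^{-1}o).
\]

\begin{lemma}\label{flow}
For $h\in\cH$ and $x\in\tM$ there is a unique geodesic $t\mapsto\psi^h_t(x)$ with $\psi^h_0(x)=x$ and
\[
h(\psi_t^h(x))=h(x)-t\qquad\text{for all }t\in\RR .
\]
Every point $y$ with $h(x)-h(y)=d(x,y)$ equals $\psi^h_{d(x,y)}(x)$. The maps $\psi^h_t$ form a flow on $\tM$, the point $\psi^h_t(x)$ is continuous in $(h,t,x)$, and $\psi^{\gamma h}_t(\gamma x)=\gamma\psi^h_t(x)$.
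\end{lemma}

\begin{proof}
Let $q_j$ define $h$, and let $c_j$ be the complete geodesic that starts at $x$ in the direction of $q_j$. As it is minimizing, $d(c_j(t),q_j)=d(x,q_j)-t$ for all $t\le d(x,q_j)$. Hence any limit $c$ of the $c_j$ satisfies $h(c(t))=h(x)-t$ on $\RR$.

If $h(x)-h(y)=d(x,y)$, then $d(c(-1),y)\ge h(c(-1))-h(y)=1+d(x,y)$. So the broken geodesic through $c(-1),x,y$ has no corner, and $y=c(d(x,y))$. This gives the second assertion and uniqueness. The flow property and equivariance follow from uniqueness. So does continuity, because the defining identity passes to limits.
\end{proof}

The proof shows that the geodesics $c_j$ converge to the orbit of $x$.

\subsection{Quasi-convexity}

\begin{definition}\label{def-qc}
The space $\tM$ is \emph{quasi-convex} if there are constants $K,C\geq0$ such that the Hausdorff distance between any two segments $[x,y]$ and $[x',y']$ is at most $K\max\{d(x,x'),d(y,y')\}+C$.
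\end{definition}

From now on $\tM$ is quasi-convex. We use this only through the next lemma.

\begin{lemma}\label{forward}
There is $L\ge1$ such that for all $h\in\cH$ and $x,y\in\tM$,
\begin{equation}\label{eq-forward}
d(\psi^h_t(x),\psi^h_t(y))\le L\,(d(x,y)+1)\qquad\text{for all } t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $q_j$ define $h$, let $c_j,c_j'$ parametrize $[x,q_j]$ and $[y,q_j]$, and put $\Delta=Kd(x,y)+C$. For $j$ large there is $u$ with $d(c_j(t),c_j'(u))\le\Delta$. Comparing the distances from these two points to $q_j$ gives $|t-u|\le\Delta+d(x,y)$. Hence $d(c_j(t),c_j'(t))\le2\Delta+d(x,y)$. Now let $j\to\infty$.
\end{proof}

\subsection{Amenability and mass transport}

A group is \emph{amenable} if each of its actions by homeomorphisms on a nonempty compact metrizable space preserves a Borel probability measure. Amenability passes to subgroups and quotients. Groups of subexponential growth are amenable, and nonabelian free groups are not.

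Our counting arguments rely on the mass transport principle, familiar from percolation theory \cite{BLPS}.

\begin{lemma}\label{mtp}
Let $\Gamma$ act on a probability space $(\Omega,\mu)$ preserving $\mu$. Let $F:\Omega\times\Gamma\times\Gamma\to[0,\infty)$ be measurable, with $F(\gamma\omega,\gamma\alpha,\gamma\beta)=F(\omega,\alpha,\beta)$ for all $\gamma\in\Gamma$. Then
\[
\int\sum_{\beta}F(\omega,1,\beta)\,d\mu=\int\sum_{\alpha}F(\omega,\alpha,1)\,d\mu .
\]
\end{lemma}

\begin{proof}
We have $\int F(\omega,1,\beta)\,d\mu=\int F(\beta^{-1}\omega,\beta^{-1},1)\,d\mu=\int F(\omega,\beta^{-1},1)\,d\mu$. Sum over $\beta$.
\end{proof}

\section{Invariant measures at infinity are supported on parallel horofunctions}

In this section we show that an invariant measure turns the one-sided estimate \eqref{eq-forward} into a two-sided one. Put
\[
R=2+2L,\qquad \Lambda=L(2R+1)+4L .
\]

\begin{definition}
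A horofunction $h$ is \emph{parallel} if
\begin{equation}\label{eq-parallel}
d(\psi^h_t(x),\psi^h_t(y))\le \Lambda\,(d(x,y)+1)\qquad\text{for all }x,y\in\tM\text{ and all } t\in\RR .
\end{equation}
The parallel horofunctions form a compact invariant set $\cP\subset\cH$.
\end{definition}

\begin{theorem}\label{parallel}
The support of every $\Gamma$-invariant probability measure $\nu$ on $\cH$ is contained in $\cP$.
\end{theorem}

We measure the spreading of orbits in the past by the continuous functions
\[
W_t(h)=\diam\psi^h_{-t}(B_2(o)),\qquad t\ge0,
\]
which we first bound on average.

\begin{lemma}\label{average}
For every $t\geq0$ we have $\int W_t\,d\nu\le 2N(R)$.
\end{lemma}

\begin{proof}
Let $F(h,\alpha,\beta)$ be $1$ if $d(\psi^h_t(\beta o),\alpha o)\le R$ and $0$ otherwise, and let $m(h)=\sum_\beta F(h,1,\beta)$. Since $\sum_\alpha F(h,\alpha,1)\le N(R)$, Lemma \ref{mtp} gives $\int m\,d\nu\le N(R)$.

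If $z\in\psi^h_{-t}(B_2(o))$ and $\beta=[z]$, then $d(\psi^h_t(\beta o),\psi^h_t(z))\le2L$ by \eqref{eq-forward}, so $F(h,1,\beta)=1$. Hence $\psi^h_{-t}(B_2(o))$ is covered by $m(h)$ balls of radius $1$. This set is connected, so its diameter is at most $2m(h)$.
\end{proof}

The second step uses the fact that two orbits can come together from far apart only once.

\begin{proof}[Proof of Theorem \ref{parallel}]
Fix $u>0$. We claim that $\nu(W_u>\Lambda)=0$. Given $h$, we say that a pair $(\alpha,\beta)\in\Gamma^2$ \emph{merges at step} $j\ge1$ if
\[
d\big(\psi^h_{(j-1)u}(\alpha o),\psi^h_{(j-1)u}(\beta o)\big)>L(2R+1)
\quad\text{and}\quad
d\big(\psi^h_{ju}(\alpha o),\psi^h_{ju}(\beta o)\big)\le 2R .
\]
By \eqref{eq-forward}, after a merging step the distance never again exceeds $L(2R+1)$. So each pair merges at most once.

Fix $T>0$. Let $F_j(h,\gamma,\alpha)$ be $1$ if $d(\psi^h_{ju}(\alpha o),\gamma o)\le R$ and there is $\beta$ with $d(\alpha o,\beta o)\le T+2$ such that $(\alpha,\beta)$ merges at step $j$. Let it be $0$ otherwise. Then for every $h$,
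\begin{equation}\label{eq-merge}
\sum_{j\ge1}\sum_\gamma F_j(h,\gamma,1)\le N(R)\,N(T+2).
\end{equation}

Suppose that $W_u(h)>\Lambda$ and $W_{ju}(h)\le T$. Choose $x,y\in B_2(o)$ such that $d(\psi^h_{-u}(x),\psi^h_{-u}(y))>\Lambda$, and put $\alpha=[\psi^h_{-ju}(x)]$ and $\beta=[\psi^h_{-ju}(y)]$. Then $d(\alpha o,\beta o)\le T+2$. For $t\ge0$, the points $\psi^h_t(\alpha o)$ and $\psi^h_t(\beta o)$ lie within $2L$ of $\psi^h_{t-ju}(x)$ and $\psi^h_{t-ju}(y)$ respectively. So at time $ju$ both lie in $B_R(o)$, while at time $(j-1)u$ their distance exceeds $\Lambda-4L=L(2R+1)$. Thus $F_j(h,1,\alpha)=1$.

Lemma \ref{mtp} and \eqref{eq-merge} now give
\[
\sum_{j\ge1}\nu\big(W_u>\Lambda,\ W_{ju}\le T\big)<\infty .
\]
By Lemma \ref{average}, each term is at least $\nu(W_u>\Lambda)-2N(R)/T$. Hence $\nu(W_u>\Lambda)\le2N(R)/T$ for every $T$, which proves the claim.

By continuity, $W_u\le\Lambda$ on the support of $\nu$ for every $u>0$. Let $h$ be in the support, and let $d(x,y)\le1$. Both points lie in $B_2([x]o)$, and $[x]^{-1}h$ is also in the support. Therefore $d(\psi^h_{-u}(x),\psi^h_{-u}(y))\le\Lambda$. Subdividing segments, we get \eqref{eq-parallel} for $t<0$. For $t\geq0$ it follows from \eqref{eq-forward}.
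\end{proof}

\section{Slopes of horofunctions and the Borsuk--Ulam theorem}

This section brings in the finite dimension of $M$.

\begin{definition}
For $h,k\in\cP$, the \emph{slope} of $k$ along $h$ is
\[
s(h,k)=\lim_{|t|\to\infty}\frac{k(x)-k(\psi^h_t(x))}{t},
\]
provided that this two-sided limit exists.
\end{definition}

By \eqref{eq-parallel}, neither the existence of the limit nor its value depends on $x$. We put $s=0$ where the limit does not exist. Then $s$ is a Borel function with
\[
|s|\le1,\qquad s(h,h)=1,\qquad s(\gamma h,\gamma k)=s(h,k).
\]
Our aim is the following statement.

\begin{theorem}\label{rank}
Let $m\geq 1$ and let $\mu$ be a probability measure on $\cP^m$ that is invariant under the diagonal action of $\Gamma$. For $\mu$-almost every $(h_1,\dots,h_m)$, the matrix $\big(s(h_i,h_j)\big)_{i,j}$ has rank at most $n$.
\end{theorem}

\subsection{Existence of slopes}

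\begin{lemma}\label{slopes}
Let $\mu$ be a $\Gamma$-invariant probability measure on $\cP^2$. For $\mu$-almost every $(h,k)$ the limit defining $s(h,k)$ exists, and if it equals $1$ then there is $x$ with $\psi^h_t(x)=\psi^k_t(x)$ for all $t$.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts freely, properly and cocompactly on $\cP^2\times\tM$. Let $Z$ be the quotient. We identify finite measures on $Z$ with $\Gamma$-invariant Radon measures on $\cP^2\times\tM$. The flow $\Psi_t(h,k,x)=(h,k,\psi^h_t(x))$ descends to a continuous flow on $Z$. Let $\eta$ be a weak limit point, as $T\to\infty$, of the measures
\[
\eta_T=\frac1T\int_0^T(\Psi_t)_*(\mu\times\vol)\,dt .
\]
It is invariant under the flow.

We first check that if $E\subset\cP^2$ is a Borel set with $\eta(E\times\tM)=0$, then $\mu(E)=0$. By \eqref{eq-parallel}, the set $\psi^h_{-t}(B_{2\Lambda}(o))$ contains $B_1(\psi^h_{-t}(o))$, whose volume is at least some constant $v_0>0$. So $\eta_T(E'\times B_{2\Lambda}(o))\ge v_0\,\mu(E')$ for every compact $E'\subset E$. A lower bound for the measure of a compact set passes to weak limits. Hence $\mu(E')=0$, and so $\mu(E)=0$.

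Now apply Birkhoff's theorem to the map $\Psi_1$ of $(Z,\eta)$ and the continuous function $f(h,k,x)=k(x)-k(\psi^h_1(x))$. The forward and backward averages of $f$ converge $\eta$-almost everywhere to the same limit. The sums telescope, so at these points the slope exists and equals that limit. On the invariant subset of $Z$ where the slope is $1$, the integral of $1-f$ vanishes. Since $f\le1$, we have $f=1$ almost everywhere on this subset. By Lemma \ref{flow}, the equality $f(h,k,x)=1$ implies that the orbits of $x$ under $\psi^h$ and $\psi^k$ coincide.

The pairs having a common orbit form a $\sigma$-compact set. So the set $E$ of pairs for which the lemma fails is Borel, and we have shown that $\eta(E\times\tM)=0$. Hence $\mu(E)=0$.
\end{proof}

\subsection{Composing several flows}

Let $\mu$ be as in Theorem \ref{rank}. For $\omega=(h_1,\dots,h_m)$ write $s_{ij}=s(h_i,h_j)$. For $a\in\RR^m$ and $T\geq1$ define
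\[
x_0=o,\qquad x_i=\psi^{h_i}_{Ta_i}(x_{i-1}),\qquad Q_T(\omega,a)=x_m,
\]
and
\[
e_T(\omega,a)=\max_{j}\Big|\frac{h_j(Q_T(\omega,a))}{T}+\sum_{i}a_is_{ij}\Big| .
\]
Although the flows need not commute, the horofunctions are almost linear in $a$:

\begin{lemma}\label{linear}
As $T\to\infty$, the function $\sup_{\|a\|=1}e_T(\omega,a)$ tends to $0$ in $\mu$-probability.
\end{lemma}

\begin{proof}
First fix $a$, a number $\eps>0$, and indices $i,j$ with $a_i\ne0$. Let
\[
E_T=\big\{\omega:\ \big|h_j(o)-h_j(\psi^{h_i}_{Ta_i}(o))-Ta_is_{ij}\big|>\eps T\big\}.
\]
By Lemma \ref{slopes}, $\mu(E_T)\to0$. We need the same information at the point $x_{i-1}$, which depends on $\omega$.

We have $x_{i-1}=\Theta_\omega(o)$, where $\Theta_\omega=\psi^{h_{i-1}}_{Ta_{i-1}}\circ\dots\circ\psi^{h_1}_{Ta_1}$ satisfies $\Theta_{\gamma\omega}\circ\gamma=\gamma\circ\Theta_\omega$. By \eqref{eq-parallel}, the diameter of $\Theta_\omega^{-1}(D)$ is bounded in terms of $m$ and $\Lambda$. So this set contains at most $c$ points of $\Gamma o$, with $c$ independent of $T$ and $\omega$. Apply Lemma \ref{mtp} to the function $F(\omega,\alpha,\beta)$ that equals $1$ if $[\Theta_\omega(\alpha o)]=\beta$ and $\beta^{-1}\omega\in E_T$, and $0$ otherwise. We get
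\[
\mu\big\{\omega:\ [x_{i-1}]^{-1}\omega\in E_T\big\}\le c\,\mu(E_T).
\]
Outside this set the element $\beta=[x_{i-1}]$ satisfies
\[
\big|h_j(\beta o)-h_j(\psi^{h_i}_{Ta_i}(\beta o))-Ta_is_{ij}\big|\le\eps T,
\]
because slopes are $\Gamma$-invariant. Replacing $\beta o$ by $x_{i-1}$ changes the left side by at most $1+2\Lambda$. Hence $(h_j(x_{i-1})-h_j(x_i))/T\to a_is_{ij}$ in probability. This is trivially true when $a_i=0$ as well. Summing over $i$ and using $h_j(o)=0$, we find that $e_T(\omega,a)\to0$ in probability for each fixed $a$.

Let $x_i'$ be the points associated with another vector $a'$. By \eqref{eq-parallel},
\[
d(x_i,x_i')\le\Lambda\big(d(x_{i-1},x_{i-1}')+1\big)+T|a_i-a_i'| .
\]
Therefore $|e_T(\omega,a)-e_T(\omega,a')|\le c'(\|a-a'\|+1/T)$, where $c'$ depends only on $m$ and $\Lambda$. The lemma follows by taking finer and finer finite nets in the unit sphere.
\end{proof}

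\begin{proof}[Proof of Theorem \ref{rank}]
By Lemma \ref{linear} there is a sequence $T_l\to\infty$ along which $\sup_{\|a\|=1}e_{T_l}(\omega,a)\to0$ for almost every $\omega$. Suppose that for such an $\omega$ the matrix $(s_{ij})$ has rank greater than $n$. Then there are $\delta>0$ and a subspace of $\RR^m$ of dimension $n+1$, with unit sphere $S^n$, such that $\max_j|\sum_ia_is_{ij}|\ge\delta$ for all $a\in S^n$.

The map $Q_{T_l}(\omega,\cdot):S^n\to\tM$ is continuous, and $\tM$ is homeomorphic to $\RR^n$. By the Borsuk--Ulam theorem there is $a\in S^n$ with $Q_{T_l}(\omega,a)=Q_{T_l}(\omega,-a)$. Then $2\delta\le e_{T_l}(\omega,a)+e_{T_l}(\omega,-a)$, which is false for $l$ large.
\end{proof}

\section{An equivariant map to a Euclidean space}

We now convert the bound on the rank into an isometric action of $\Gamma$ on a Euclidean space. We write $\sigma_h(t)=\psi^h_t(o)$.

\begin{theorem}\label{euclid}
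Let $\nu$ be a $\Gamma$-invariant probability measure on $\cH$. There exist a Euclidean space $V$ of dimension at most $n$, a representation $\rho:\Gamma\to O(V)$, and a $1$-Lipschitz map $\Phi:\tM\to V$ with
\begin{equation}\label{eq-equiv}
\Phi(\gamma x)=\rho(\gamma)\Phi(x)+\Phi(\gamma o),
\end{equation}
such that:
\begin{enumerate}
\item the limit $r(h)=\lim_{t\to\infty}\Phi(\sigma_h(t))/t$ exists for almost every $h$, and no proper subspace of $V$ contains $r(h)$ for almost every $h$;
\item for almost every $h$ and every $\gamma\in\ker\rho$, the function $d_\gamma$ is bounded along $\sigma_h$.
\end{enumerate}
\end{theorem}

By Theorem \ref{parallel} we may regard $\nu$ as a measure on $\cP$. Let $U$ be the orthogonal representation of $\Gamma$ on the real space $L^2(\nu)$ given by $(U_\gamma f)(k)=f(\gamma^{-1}k)$. Define a Borel map
\[
r:\cP\to L^2(\nu),\qquad r(h)=s(h,\cdot).
\]
It satisfies $r(\gamma h)=U_\gamma r(h)$. Let $V$ be the closed linear span of the support of $r_*\nu$. This subspace is invariant, and we let $\rho$ be the restriction of $U$ to it.

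\begin{lemma}\label{dim}
We have $\dim V\le n$.
\end{lemma}

\begin{proof}
Otherwise the support of $r_*\nu$ contains $n+1$ independent vectors. Then $r(h_0),\dots,r(h_n)$ are independent for a set of $(h_0,\dots,h_n)$ of positive $\nu^{n+1}$-measure. For these tuples,
\[
\int\det\big(s(h_i,k_j)\big)^2\,d\nu^{n+1}(k_0,\dots,k_n)=(n+1)!\,\det\big(\langle r(h_i),r(h_j)\rangle\big)>0 .
\]
This contradicts Theorem \ref{rank} for the measure $\nu^{2n+2}$.
\end{proof}

Disintegrate $\nu$ over the map $r$ as $\nu=\int\nu_v\,d(r_*\nu)(v)$, and put
\[
\kappa=\int\nu_v\times\nu_v\;d(r_*\nu)(v).
\]
Both marginals of $\kappa$ equal $\nu$, and $r(h)=r(k)$ for $\kappa$-almost every $(h,k)$. By uniqueness of the disintegration, $\gamma_*\nu_v=\nu_{\rho(\gamma)v}$ for almost every $v$. So $\kappa$ is $\Gamma$-invariant. If $\gamma\in\ker\rho$, it is also invariant under $(h,k)\mapsto(\gamma h,k)$.

\begin{lemma}\label{joining}
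For $\kappa$-almost every $(h,k)$ we have $\sup_{t\in\RR}d(\sigma_h(t),\sigma_k(t))<\infty$.
\end{lemma}

\begin{proof}
Let $(h_0,k_0),\dots,(h_n,k_n)$ be independent pairs with law $\kappa$, and consider the matrix
\[
\big(s(k_i,k_j)-s(h_i,k_j)\big)_{0\le i,j\le n}.
\]
It is obtained from the matrix of all slopes of the $2n+2$ horofunctions by subtracting rows and deleting rows and columns. By Theorem \ref{rank} for $\kappa^{n+1}$, it is almost surely singular.

If $i\ne j$, then $k_j$ has law $\nu$ and is independent of $(h_i,k_i)$. As $r(h_i)=r(k_i)$ in $L^2(\nu)$, the $(i,j)$ entry vanishes almost surely. So the matrix is diagonal, and its diagonal entries $1-s(h_i,k_i)$ are independent and identically distributed. Their product vanishes almost surely, so $s(h,k)=1$ for $\kappa$-almost every pair. By Lemma \ref{slopes} the two flows then have a common orbit, and by \eqref{eq-parallel} both $\sigma_h$ and $\sigma_k$ stay at bounded distance from it.
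\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
For $x\in\tM$ let $f_x\in L^2(\nu)$ be the function $k\mapsto-k(x)$, and let $\Phi(x)$ be its orthogonal projection to $V$. The map $x\mapsto f_x$ is $1$-Lipschitz. The definition of the action on $\cH$ gives $f_{\gamma x}=U_\gamma f_x+f_{\gamma o}$, and \eqref{eq-equiv} follows.

By Lemma \ref{slopes} for $\nu\times\nu$ and dominated convergence, $f_{\sigma_h(t)}/t\to r(h)$ in $L^2(\nu)$ for almost every $h$. Together with the definition of $V$, this proves (1).

Let $\gamma\in\ker\rho$. If $(h,k)$ has law $\kappa$, then so does $(\gamma h,k)$. By Lemma \ref{joining}, the function $d(\sigma_h(t),\sigma_{\gamma h}(t))$ is bounded for almost every $h$. By \eqref{eq-parallel}, the point $\gamma\sigma_h(t)=\psi^{\gamma h}_t(\gamma o)$ stays at bounded distance from $\sigma_{\gamma h}(t)$. Since $\Gamma$ is countable, (2) follows.
\end{proof}

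\section{Finiteness of the rotation part for amenable groups}

The purpose of this section is to prove:

\begin{theorem}\label{finite}
If $\Gamma$ is amenable, then the representation $\rho$ of Theorem \ref{euclid} has finite image.
\end{theorem}

Some argument is needed here even for Hadamard spaces: the groups of Leary and Minasyan \cite{LM}, which are not amenable, act cocompactly on the product of a plane and a tree and rotate the plane through an irrational angle. We shall show that the eigenvalues of $\rho$ are roots of unity by means of Kronecker's theorem. Translation lengths control their Galois conjugates, and the following result controls their denominators.

\begin{theorem}[Bieri--Strebel \cite{BS}]\label{bs}
Let $G$ be a finitely presented group without nonabelian free subgroups, and let $\chi:G\to\ZZ$ be a nonzero homomorphism. Then there are a finitely generated subgroup $H\subset\ker\chi$ and an element $t\in G$ with $\chi(t)\ne0$ such that $tHt^{-1}\subset H$ and $\ker\chi=\bigcup_{j\ge0}t^{-j}Ht^j$.
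\end{theorem}

\subsection{Bounded displacement and centralizers}

We use a standard pigeonhole argument; compare \cite[Lemma 2.2]{CS}.

\begin{lemma}\label{centralizer}
Let $G\subset\Gamma$ have finite index, let $S\subset G$ be finite, and let $Z_G(S)$ be its centralizer in $G$. If the functions $d_\alpha$, $\alpha\in S$, are bounded on a set $Y\subset\tM$, then $Y$ lies within bounded distance of $Z_G(S)o$.
\end{lemma}

\begin{proof}
For each $y\in Y$ choose $\beta_y\in G$ with $d(y,\beta_yo)\le\diam(\tM/G)$. The elements $\beta_y^{-1}\alpha\beta_y$ move $o$ a bounded distance. So the tuple $(\beta_y^{-1}\alpha\beta_y)_{\alpha\in S}$ takes finitely many values, say those at $y_1,\dots,y_p$. For each $y$ there is then an index $i$ with $\beta_y\beta_{y_i}^{-1}\in Z_G(S)$, and $d(\beta_yo,\beta_y\beta_{y_i}^{-1}o)=d(o,\beta_{y_i}^{-1}o)$.
\end{proof}

For the rest of the section $\Gamma$ is amenable. By the Tits alternative \cite{Tits}, the linear group $\rho(\Gamma)$ is virtually solvable. The identity component of its closure in $O(V)$ is therefore a torus. Let $G\subset\Gamma$ be the preimage of this torus. It has finite index, and its commutator subgroup $G'$ is contained in $\ker\rho$. Under $G$, the space $V$ is the orthogonal sum of a fixed subspace and of planes on which $G$ acts by rotations.

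Fix one of these planes, identify it with $\CC$, and let $\varphi:\tM\to\CC$ be the corresponding component of $\Phi$. By \eqref{eq-equiv}, the $1$-Lipschitz map $\varphi$ is equivariant for an action of $G$ on $\CC$ of the form
\[
\alpha\cdot z=\lambda(\alpha)z+\tau(\alpha),\qquad|\lambda(\alpha)|=1 .
\]
The group $G'$ acts by translations. So $\tau$ is a homomorphism on $G'$, and
\begin{equation}\label{eq-conj}
\tau(\gamma w\gamma^{-1})=\lambda(\gamma)\tau(w)\qquad\text{for }\gamma\in G,\ w\in G' .
\end{equation}
By Theorem \ref{euclid} there is a geodesic $\sigma=\sigma_h$ along which $\varphi$ is unbounded and every $d_\alpha$ with $\alpha\in G'$ is bounded. We want to show that $\lambda(G)$ is finite, so we may assume that $\lambda$ is not trivial.

\begin{lemma}\label{translations}
For every finite set $S\subset G'$ there is an element $w\in G'$ that commutes with $S$ and has $\tau(w)\ne0$.
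\end{lemma}

\begin{proof}
Choose $\gamma\in G$ with $\lambda(\gamma)\ne1$. It has a unique fixed point in $\CC$. By Lemma \ref{centralizer}, the geodesic $\sigma$ lies within bounded distance of an orbit of $Z_G(S\cup\gamma^{-1}S\gamma)$. As $\varphi\circ\sigma$ is unbounded, this group has an unbounded orbit in $\CC$. So it contains an element $\beta$ that moves the fixed point of $\gamma$, and the actions of $\beta$ and $\gamma$ on $\CC$ do not commute. Both $\beta$ and $\gamma\beta\gamma^{-1}$ commute with $S$, and we take $w=\gamma\beta\gamma^{-1}\beta^{-1}$.
\end{proof}

\subsection{The arithmetic of the eigenvalues}

\begin{lemma}\label{arch}
For each $\gamma\in G$ the number $\lambda(\gamma)$ is algebraic, and all its Galois conjugates have modulus at most $1$.
\end{lemma}

\begin{proof}
Using Lemma \ref{translations}, choose inductively $w_1,w_2,\ldots\in G'$ with $\tau(w_i)\ne0$, such that $w_i$ commutes with $\gamma^jw_l\gamma^{-j}$ whenever $l<i$ and $|j|\le i$. The groups $A_i=\langle w_l: l\ge i\rangle$ are abelian and decreasing. By Lemma \ref{abelian} their ranks are finite, hence constant for $i\ge m$, say. Put $w=w_m$. For every $i>m$ some positive power of $w$ lies in $A_i$, and so commutes with $\gamma^jw\gamma^{-j}$ for $|j|\le i$. Consequently, for every $J\ge n$ there is an integer $e_J\ge1$ such that the elements
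\[
u_{J,j}=\gamma^jw^{e_J}\gamma^{-j},\qquad0\le j\le J,
\]
commute pairwise. We may assume that $e_n$ divides $e_J$.

We use additive notation in the abelian groups generated by these elements. By Lemma \ref{abelian} there is a nonzero integer polynomial $P(X)=\sum_{j=0}^qp_jX^j$, of degree $q\le n$, with $\sum p_ju_{n,j}=0$. Choose it of least degree. Then $q\ge1$, and $u_{n,0},\dots,u_{n,q-1}$ are independent. Applying $\tau$ to the relation and using \eqref{eq-conj}, we get $P(\lambda(\gamma))=0$.

For $j\le q$ we have $u_{J,j}=(e_J/e_n)u_{n,j}$. Hence $\sum p_ju_{J,j}=0$, and by Lemma \ref{abelian} the formula
\[
\|c\|=\frac1{e_J}\Big|\sum_{j<q}c_ju_{J,j}\Big|
\]
defines a norm on $\RR^q$ that does not depend on $J$. Conjugating by $\gamma^i$ gives $\sum_jp_ju_{J,i+j}=0$ for $0\le i\le J-q$. So if $\sum_{j<q}c_{J,j}X^j$ is the remainder of $X^J$ modulo $P$, then $u_{J,J}=\sum_{j<q}c_{J,j}u_{J,j}$ after tensoring with $\QQ$. Translation length is invariant under conjugation, and therefore
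\[
\|(c_{J,j})_j\|=|u_{J,J}|/e_J=|w| .
\]
Thus the remainders of $X^J$ are bounded. If $\xi\in\CC$ is any root of $P$, the numbers $\xi^J=\sum_{j<q}c_{J,j}\xi^j$ are bounded, and so $|\xi|\le1$.
\end{proof}

\begin{lemma}\label{integer}
For each $\gamma\in G$ the number $\lambda(\gamma)$ is an algebraic integer.
\end{lemma}

\begin{proof}
The group $G$ is finitely presented, being the fundamental group of a closed manifold. By Lemma \ref{arch}, the field $\mathbb K=\QQ(\lambda(G))\subset\CC$ is a number field. It is stable under complex conjugation because $\bar\lambda=\lambda^{-1}$.

Suppose that the lemma fails. Then $\mathbb K$ has a discrete valuation $v$ for which $\chi=v\circ\lambda:G\to\ZZ$ is not zero. The valuation $\bar v(z)=v(\bar z)$ satisfies $\bar v\circ\lambda=-\chi$. Since $G$ is amenable, Theorem \ref{bs} applies to $\chi$ and gives $H$ and $t$. By Lemma \ref{translations} there is $w\in G'\subset\ker\chi$ with $\tau(w)\ne0$. Conjugating by a power of $t$, we may assume that $w\in H$.

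Choose a $\mathbb K$-linear map $\pi:\CC\to\mathbb K$ with $\pi(\tau(w))=1$, and put $\theta=\pi\circ\tau$. Then $\theta(\alpha\beta)=\theta(\alpha)+\lambda(\alpha)\theta(\beta)$. The group $H$ is finitely generated, and $v\circ\lambda$ and $\bar v\circ\lambda$ vanish on it. So the ultrametric inequality shows that $v\circ\theta$ and $\bar v\circ\theta$ are bounded below on $H$. On the other hand, $t^jwt^{-j}\in H$ for all $j\geq0$, and $\theta(t^jwt^{-j})=\lambda(t)^j$ by \eqref{eq-conj}. The two valuations of this number are $j\chi(t)$ and $-j\chi(t)$, and one of them tends to $-\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By Kronecker's theorem, a nonzero algebraic integer whose conjugates all have modulus at most $1$ is a root of unity. So by Lemmas \ref{arch} and \ref{integer} the finitely generated abelian group $\lambda(G)$ is torsion, hence finite. This holds for each of the planes in $V$. Therefore $\rho(G)$ is finite, and so is $\rho(\Gamma)$.
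\end{proof}

\begin{corollary}\label{central}
Suppose that $\Gamma$ is amenable. Every nonempty closed invariant subset of $\cH$ contains a parallel horofunction $h$ such that $\sigma_h$ lies within bounded distance of $A_0o$, where $A_0$ is the center of a subgroup of finite index in $\Gamma$.
\end{corollary}

\begin{proof}
The subset carries an invariant probability measure. By Theorem \ref{finite}, the group $\Gamma_0=\ker\rho$ has finite index, so it has a finite generating set $S$. Choose $h$ in the support of the measure so that it satisfies item (2) of Theorem \ref{euclid}. It is parallel by Theorem \ref{parallel}. Now apply Lemma \ref{centralizer} to $\Gamma_0$, $S$ and $\sigma_h$.
\end{proof}

\section{Proof of the main theorem and consequences for entropy and spectrum}

It remains to show that the central elements given by Corollary \ref{central} account for the whole group. We apply the corollary to the Busemann function of an arbitrary axis.

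\begin{proposition}\label{powers}
Suppose that $\Gamma$ is amenable, and that its center $A$ has maximal rank among the centers of its subgroups of finite index. Then every element of $\Gamma$ has a positive power in $A$.
\end{proposition}

\begin{proof}
Let $\gamma\ne1$, let $c$ be an axis of $\gamma$, and put $b=b_c-b_c(o)\in\cH$. The geodesic $c$ is an orbit of $\psi^b$. By Theorem \ref{axes}, for each $a\in A$ the number $\chi(a)=b(x)-b(ax)$ does not depend on $x$. Let $\cH_b$ be the closure of $\Gamma b$. Since $A$ is central,
\begin{equation}\label{eq-additive}
k(x)-k(ax)=\chi(a)\qquad\text{for all }k\in\cH_b,\ a\in A,\ x\in\tM .
\end{equation}

Take $h\in\cH_b$ and $A_0$ as in Corollary \ref{central}, where $A_0$ is the center of $\Gamma_0$. The subgroup $A\cap\Gamma_0$ of $A_0$ has the same rank as $A$. By maximality and Lemma \ref{abelian}, it has finite index in $A_0$. Hence $\sigma=\sigma_h$ lies within bounded distance of $Ao$, and its image in $\tM/A$ is relatively compact. We can therefore find times $t_i$ with $T_i=t_{i+1}-t_i\to\infty$, and elements $a_i\in A$, such that
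\[
d\big(a_i\sigma(t_i),\sigma(t_{i+1})\big)\to0 .
\]
By Lemma \ref{abelian} and by \eqref{eq-additive} for $h$,
\[
|a_i|=d(\sigma(t_i),a_i\sigma(t_i))=T_i+o(1),\qquad
\chi(a_i)=h(\sigma(t_i))-h(a_i\sigma(t_i))=T_i+o(1).
\]

We claim that all elements of $\cH_b$ have the same flow. Fix $x\in\tM$ and let $c_i$ parametrize the segment $[x,a_ix]$, whose length is $|a_i|$. A subsequence converges to a ray $c_\infty$. Every $k\in\cH_b$ is $1$-Lipschitz and satisfies \eqref{eq-additive}, so
\[
k(x)-k(c_i(t))\ge t-\big(|a_i|-\chi(a_i)\big)\qquad\text{for }0\le t\le|a_i| .
\]
In the limit, $k(x)-k(c_\infty(t))=t$. By Lemma \ref{flow}, $\psi^k_t(x)=c_\infty(t)$ for $t\ge0$. The ray $c_\infty$ does not depend on $k$, which proves the claim.

In particular the axis $c$ is an orbit of $\psi^h$. Since $h$ is parallel, $c$ stays at bounded distance from $\sigma$, and hence from $Ao$. So the powers of $\gamma$ lie in finitely many cosets of $A$.
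\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $g$ is flat, then $\Gamma$ has polynomial growth and is amenable.

Conversely, suppose that $\Gamma$ is amenable. The centers of its subgroups have rank at most $n$. After replacing $M$ by a finite covering, we may thus assume the hypothesis of Proposition \ref{powers}. We show that $\Gamma$ is then abelian.

Otherwise there is a commutator $w\ne1$. Some power $a=w^m$ with $m\geq 1$ is central, and $a\ne1$ because $\Gamma$ is torsion free. Let $c$ be an axis of $a$. By Theorem \ref{axes}, the number $b_c(x)-b_c(\gamma x)$ is independent of $x$ for every $\gamma\in\Gamma$, so it defines a homomorphism $\Gamma\to\RR$. This homomorphism vanishes on $w$, and hence on $a$. But evaluating at $x=c(0)$ shows that its value on $a$ is $|a|>0$, a contradiction.

Thus $\Gamma$ is abelian, and $g$ is flat by Theorem \ref{hopf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
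If $g$ is not flat, then $\Gamma$ is nonamenable by Theorem \ref{main}, so it has exponential growth. Thus (1) implies (4). By Dinaburg \cite{Dinaburg} and Manning \cite{Manning}, exponential growth of $\pi_1(M)$ forces positive topological entropy for every smooth metric on $M$. So (4) implies (3), which contains (2). Flat metrics have zero topological entropy, so (2) implies (1). Finally, Brooks \cite{Brooks} proved that the bottom of the spectrum of $\tM$ is zero exactly when $\Gamma$ is amenable. With Theorem \ref{main}, this shows that (1) and (5) are equivalent.
\end{proof}

\begin{remark}
The proof of Theorem \ref{main} uses \eqref{eq-forward} only on the sets $\cH_b$, and this inequality passes to translates and limits. So Theorems \ref{main} and \ref{main2} hold under a hypothesis that involves only closed geodesics: for the Busemann function of each axis, \eqref{eq-forward} holds with some constant $L$, which may depend on the axis.
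\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} Adams, S., Ballmann, W.: \textit{Amenable isometry groups of Hadamard spaces}. Math. Ann. 312 (1998), 183--195.

\bibitem{Avez} Avez, A.: \textit{Vari\'et\'es riemanniennes sans points focaux}. C. R. Acad. Sci. Paris S\'er. A 270 (1970), 188--191.

\bibitem{BLPS} Benjamini, I., Lyons, R., Peres, Y., Schramm, O.: \textit{Group-invariant percolation on graphs}. Geom. Funct. Anal. 9 (1999), 29--66.

\bibitem{BS} Bieri, R., Strebel, R.: \textit{Almost finitely presented soluble groups}. Comment. Math. Helv. 53 (1978), 258--278.

\bibitem{Brooks} Brooks, R.: \textit{The fundamental group and the spectrum of the Laplacian}. Comment. Math. Helv. 56 (1981), 581--598.

\bibitem{BI} Burago, D., Ivanov, S.: \textit{Riemannian tori without conjugate points are flat}. Geom. Funct. Anal. 4 (1994), 259--269.

\bibitem{CS} Croke, C., Schroeder, V.: \textit{The fundamental group of compact manifolds without conjugate points}. Comment. Math. Helv. 61 (1986), 161--175.

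\bibitem{Dibble} Dibble, J.: \textit{Abelian subgroups of the fundamental group of a space with no conjugate points}. arXiv:1811.10095.

\bibitem{Dinaburg} Dinaburg, E. I.: \textit{A connection between various entropy characterizations of dynamical systems}. Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971), 324--366.

\bibitem{FM} Freire, A., Ma\~n\'e, R.: \textit{On the entropy of the geodesic flow in manifolds without conjugate points}. Invent. Math. 69 (1982), 375--392.

\bibitem{Hopf} Hopf, E.: \textit{Closed surfaces without conjugate points}. Proc. Nat. Acad. Sci. USA 34 (1948), 47--51.

\bibitem{IK} Ivanov, S., Kapovitch, V.: \textit{Manifolds without conjugate points and their fundamental groups}. J. Differential Geom. 96 (2014), 223--240. arXiv:1205.4455.

\bibitem{LM} Leary, I., Minasyan, A.: \textit{Commensurating HNN extensions: nonpositive curvature and biautomaticity}. Geom. Topol. 25 (2021), 1819--1860.

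\bibitem{Leb} Lebedeva, N. D.: \textit{On spaces of polynomial growth with no conjugate points}. St. Petersburg Math. J. 16 (2005), 341--348.

\bibitem{Manning} Manning, A.: \textit{Topological entropy for geodesic flows}. Ann. of Math. 110 (1979), 567--573.

\bibitem{PR} Potrie, R., Ruggiero, R. O.: \textit{The stability conjecture for geodesic flows of compact manifolds without conjugate points and quasi-convex universal covering}. arXiv:2311.12979.

\bibitem{Shalom} Shalom, Y.: \textit{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}. Acta Math. 192 (2004), 119--185.

\bibitem{Tits} Tits, J.: \textit{Free subgroups in linear groups}. J. Algebra 20 (1972), 250--270.

\bibitem{Zimmer} Zimmer, R. J.: \textit{Curvature of leaves in amenable foliations}. Amer. J. Math. 105 (1983), 1011--1022.

\end{thebibliography}

\end{document}
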